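# Equation of state of two-dimensional Fermi gases in the BEC limit to all logarithmic orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the ground-state equation of state of a two-dimensional spin-1/2 Fermi gas with zero-range attraction in the BEC limit, with a rigorous error bound and in the thermodynamic limit. Gaussian fluctuation theory reproduces the form of Popov's Bose-gas pressure in this regime, but it does not control the neglected fluctuations. We prove that the exact pressure equals that of a gas of bosonic hard disks, up to a relative error which vanishes as a power of $\mu_{\rm B}/\varepsilon_{\rm B}$. Here $\mu_{\rm B}$ is the dimer chemical potential and $\varepsilon_{\rm B}$ is the binding energy. The disk diameter is the scattering length $a_{\rm B}$ of the exact four-fermion problem, which we show to be finite and nonzero. The two gases therefore agree to every order in $1/\ln(\varepsilon_{\rm B}/\mu_{\rm B})$. In particular, Popov's formula, including its constant term, holds for the Fermi gas.

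## I. Introduction

A two-dimensional (2D) Fermi gas with $s$-wave attraction evolves from a Bardeen-Cooper-Schrieffer (BCS) superfluid into a Bose-Einstein condensate (BEC) of dimers as the binding energy $\varepsilon_{\rm B}$ grows [1]. Mean-field theory gives a pressure that does not depend on the attraction. Experiments [2] and quantum Monte Carlo simulations [3,4] find instead that the pressure becomes small on the BEC side, as it should for weakly repelling bosons.

Salasnich and Toigo [5] traced this behavior to Gaussian fluctuations, using a pole approximation. He, Lü, Cao, Hu, and Liu [6] treated the Gaussian pair fluctuations (GPF) in full. Near the vacuum they obtained a pressure of Popov's form [7,8], and by matching the two they found a boson scattering length $a_{\rm B}\simeq0.56a_{\rm 2D}$, where $a_{\rm 2D}$ is the atomic scattering length. The numerical solution of the four-body problem gives about the same value [9]. However, the GPF truncation is uncontrolled. The authors of Ref. [6] suggested that an exact low-density expansion might exist in 2D, like the diagrammatic one known in 3D [10].

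For elementary bosons, exact results are available. Lieb and Yngvason proved Schick's leading term [11], and Fournais, Girardot, Junge, Morin, and Olivieri proved the next two terms [12]. These proofs need a nonnegative pair potential and do not apply to dimers. For fermions, the zero-range Hamiltonian was constructed in Refs. [13,14]. Goto [15] recently proved that its energy is at least $-\varepsilon_{\rm B}\sqrt{N_\uparrow N_\downarrow}$. This locates the vacuum transition, but does not give the interaction energy of the dimers. In 3D, a bosonic description has also been derived within Bogoliubov-Hartree-Fock theory [16]. We know of no published derivation of the 2D dimer equation of state from the full many-fermion Hamiltonian.

In this work we give such a derivation. Let $P_{\rm F}$ be the pressure of the Fermi gas at dimer chemical potential $\mu_{\rm B}$, measured from the dimer energy. Let $P_{\rm B}$ be the pressure of bosonic hard disks of mass $m_{\rm B}=2m$, whose diameter is the exact dimer-dimer scattering length $a_{\rm B}$. We prove that there are constants $C,\vartheta>0$ such that

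$$
\big|P_{\rm F}(\mu_{\rm B})-P_{\rm B}(\mu_{\rm B})\big|\le C\,m\mu_{\rm B}^2\left(\frac{\mu_{\rm B}}{\varepsilon_{\rm B}}\right)^{\vartheta}
\tag{1}
$$

for all sufficiently small $\mu_{\rm B}/\varepsilon_{\rm B}>0$. Together with Ref. [12], this gives

$$
P_{\rm F}=\frac{m_{\rm B}\mu_{\rm B}^2}{8\pi}\left[\ln\frac{4}{m_{\rm B}\mu_{\rm B}a_{\rm B}^2e^{2\gamma+1}}+\frac12+o(1)\right],
\tag{2}
$$

where $\gamma$ is Euler's constant. Equation (1) is much stronger than Eq. (2): the internal structure of the dimers enters no order of the logarithmic expansion except through $a_{\rm B}$.

Section II defines the model and bounds the numbers of unpaired and crowded atoms. Section III constructs $a_{\rm B}$ and compares dimers with hard disks in a finite box. Section IV takes the thermodynamic limit, and Sec. V is a summary. Two appendices contain the technical estimates.

We set $\hbar=1$, $m=1/2$, $\varepsilon_{\rm B}=2$, and write $\mu$ for $\mu_{\rm B}$. The notation $A\lesssim B$ means $A\le CB$. Positive constants $C,c$ never depend on the particle number, the volume, or $\mu$.

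## II. Hamiltonian and grand potential

### A. Zero-range Hamiltonian

Let $a(x)$ and $b(x)$ annihilate up and down atoms, and put $h=-\Delta+1$. We measure the energy from the dimer threshold, using $K=H+\varepsilon_{\rm B}N/2$. With a momentum cutoff $\Lambda$,

$$
K=H_0-U\,\Gamma_\Lambda^\dagger\Gamma_\Lambda,\qquad H_0=\int dx\,(a^\dagger ha+b^\dagger hb),\qquad \frac1U=\int_{|k|<\Lambda}\frac{d^2k}{(2\pi)^2}\frac1{2h_k}.
$$

Here $(\Gamma\psi)(x)=b(x)a(x)\psi$, and $\Gamma_\Lambda$ restricts both annihilated momenta to $|k|<\Lambda$.

The zero-range model is the standard closed quadratic form [13–15]

$$
Q(\psi)=\langle\psi_{\rm r},H_0\psi_{\rm r}\rangle+\langle\xi,\Phi\xi\rangle,\qquad \psi=\psi_{\rm r}+H_0^{-1}\Gamma^\dagger\xi .
\tag{3}
$$

The regular part $\psi_{\rm r}$ has finite kinetic energy. The contact amplitude $\xi(x)$ is a state of $N-2$ atoms, and $\|\xi\|^2=\int dx\,\|\xi(x)\|^2$.

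The operator $\Phi$ is the limit of $\Phi_\Lambda=U^{-1}-\Gamma_\Lambda H_0^{-1}\Gamma_\Lambda^\dagger$. Its diagonal part is $(8\pi)^{-1}\ln(1+P^2/4+H_0/2)$, where $P$ is conjugate to $x$, and this part must have finite expectation in $\xi$. The remaining terms have kernels of fixed sign and are bounded at each $N$ [13]. The diagonal part of $\Phi_\Lambda$ is bounded by $C\ln(2+P^2+H_0)$, so dominated convergence gives $\langle\xi,\Phi_\Lambda\xi\rangle\to\langle\xi,\Phi\xi\rangle$.

We use two locality properties, derived in Appendix A. They also hold without antisymmetry.

(L1) If $\chi$ is a real, bounded Lipschitz function on configuration space, then $\chi\psi$ lies in the form domain and

$$
Q(\chi\psi)\le{\rm Re}\,Q(\psi,\chi^2\psi)+\|\psi\nabla\chi\|^2 .
$$

(L2) States whose supports are a positive distance apart are $Q$-orthogonal. On states in which given groups of atoms stay a positive distance apart, $Q$ is the sum of the forms of the groups.

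The negative of the grand potential per unit area in a square of side $L$ is

$$
p(L)=L^{-2}\sup\,[\mu N/2-Q(\psi)].
\tag{4}
$$

The supremum runs over all $N_\uparrow,N_\downarrow$ and all normalized states supported in the square. By (L2), such squares can be placed side by side with arbitrarily thin gaps. Hence $P_{\rm F}=\lim_{L\to\infty}p(L)=\sup_Lp(L)$.

### B. Sum-of-squares bound on the energy

Let $f_{t,x}=e^{-th}\delta_x$. Explicitly,

$$
f_{t,x}(y)=p_t(x-y),\qquad p_t(x)=\frac{e^{-t-x^2/4t}}{4\pi t},\qquad \|f_{t,x}\|^2=\frac{e^{-2t}}{8\pi t}.
$$

Write $a(f)=\int fa$ and $b(f)=\int fb$. The anticommutation relations give

$$
\|a(f)\psi\|^2+\|a^\dagger(f)\psi\|^2=\|f\|^2\|\psi\|^2 ,
\tag{5}
$$

and likewise for $b$. With $f=f_{t,x}$, define

$$
\begin{aligned}
r_\uparrow&=2a(hf)\psi-b^\dagger(f)\xi(x),\qquad r_\downarrow=2b(hf)\psi+a^\dagger(f)\xi(x),\\
\epsilon(t,x)^2&=\|r_\uparrow\|^2+\|r_\downarrow\|^2+\|a(f)\xi(x)\|^2+\|b(f)\xi(x)\|^2 .
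\end{aligned}
\tag{6}
$$

We claim that

$$
Q(\psi)\ge\frac12\int_0^\infty dt\int dx\;\epsilon(t,x)^2 .
\tag{7}
$$

To see this, restrict $f$ to momenta below $\Lambda$ and replace $\psi$ by $\psi_\Lambda=\psi_{\rm r}+H_0^{-1}\Gamma_\Lambda^\dagger\xi$. The right side then has three kinds of terms.

(i) Since $\int_0^\infty2h^2e^{-2th}dt=h$, the terms quadratic in $\psi_\Lambda$ are at most $\langle\psi_\Lambda,H_0\psi_\Lambda\rangle$.

(ii) The mixed terms contain $b(f)a(hf)+b(hf)a(f)=-\partial_t[b(f)a(f)]$. They integrate to $-2{\rm Re}\langle\xi,\Gamma_\Lambda\psi_\Lambda\rangle$.

(iii) By Eq. (5), the terms quadratic in $\xi$ give $\|\xi\|^2\int dt\,\|f\|^2=\|\xi\|^2/U$.

Their sum is at most $\langle\psi_{\rm r},H_0\psi_{\rm r}\rangle+\langle\xi,\Phi_\Lambda\xi\rangle$. Fatou's lemma gives Eq. (7) as $\Lambda\to\infty$.

In particular $Q\ge0$, which is already known from Ref. [15]. What we need in addition is the explicit remainder in Eq. (7).

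Positivity and (L1) imply

$$
Q(\psi\cos\alpha)\le Q(\psi)+\|\psi\nabla\alpha\|^2
\tag{8}
$$

for any permutation-symmetric Lipschitz function $\alpha$. Multiplication by a symmetric $\chi$ is therefore bounded by $C(\|\chi\|_\infty+\|\nabla\chi\|_\infty)$ in the form norm $(Q(\psi)+\|\psi\|^2)^{1/2}$.

### C. Unpaired and crowded atoms

For a normalized $N$-atom state, we define three expected numbers of atoms:

- $T_s$ counts atoms with at least two others within distance $s$.
- $U_s$ counts atoms with no atom of opposite spin within distance $s$.
- $M_s$ counts atoms with at least one other within distance $s$.

Appendix B derives from Eq. (7) the bounds

$$
T_s\lesssim s^2\ln s\;Q(\psi),\qquad U_s\lesssim Q(\psi)+e^{-cs}N\qquad(s\ge2),
\tag{9}
$$

$$
M_s\lesssim s^2\ln^2\!s\;[Q(\psi)+N]\qquad(s\le1/2).
\tag{10}
$$

The bound on $T_s$ expresses the repulsion between dimers, uniformly in $N$.

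As a first application, let $L\ge\mu^{-1/2}$ and consider a state in Eq. (4) with $Q\le\mu N/2$. Dividing the square into cells of diameter $s\le L$ shows that $T_s\ge N-CL^2/s^2$. For $s^2=c/(\mu|\ln\mu|)$, Eq. (9) gives $T_s\le N/2$. Thus

$$
N\lesssim\mu|\ln\mu|L^2,\qquad p(L)\lesssim\mu^2|\ln\mu| .
\tag{11}
$$

The momentum bound (B7) makes sets of bounded energy in the square compact. The supremum in Eq. (4) is therefore attained.

## III. Strong coupling limit: From dimers to hard disks

From now on, $\chi$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We write $\chi_\rho(x)=\chi(x/\rho)$.

The relative motion of an unlike pair has a Hamiltonian $k$ with spectrum $\{0\}\cup[2,\infty)$. Its ground state is $\varphi(r)=K_0(|r|)/\sqrt\pi$.

### A. Composite boson scattering length

Consider two up and two down atoms. Remove the center of mass and call the resulting form $q$. Let $D$ be the diameter of a configuration, and let $d$ be the largest distance from an atom to its nearest atom of opposite spin. Applying Eq. (9) with a very broad center-of-mass wave packet gives

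$$
\|Z\,1_{D\le s}\|^2\lesssim s^2\ln s\;q(Z).
\tag{12}
$$

It also gives $q(Z)\ge c\|Z\|^2$ whenever $Z$ is supported where $d$ exceeds a fixed constant.

Choose a pairing, with internal coordinates $r_1,r_2$ and dimer separation $X$, and set

$$
\theta=[1-\chi(X)]\,\chi(8r_1/|X|)\,\chi(8r_2/|X|).
$$

By (L2), on the support of $\theta$ the form $q$ reduces to the form $q_0$ of $-\Delta_X+k_1+k_2$. Suppose $f$ is supported there and is symmetric under exchange of the dimers. Then $\mathcal Af=(f-\mathcal Pf)/\sqrt2$, where $\mathcal P$ exchanges the up atoms, is a fermionic state with the same norm and energy.

A *zero-energy solution* is a function $\Psi$, locally in the form domain, such that $q(f,\Psi)=0$ for every compactly supported $f$. We call a function *negligible* if, after a smooth cutoff to the shell $D\sim\rho$, its form norm is $O(e^{-c\rho})$. We now show that there is exactly one $a_{\rm B}\in(0,\infty)$ for which a zero-energy solution has the form

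$$
\Psi=\Psi_{\rm as}+\text{negligible},\qquad \Psi_{\rm as}=\mathcal A\Big[\theta\ln\frac{|X|}{a_{\rm B}}\,\varphi(r_1)\varphi(r_2)\Big].
\tag{13}
$$

This is the usual definition of the dimer-dimer scattering length.

*Existence.* Put $\Psi_0=\mathcal A[\theta\ln|X|\,\varphi\varphi]$. The source $S=K\Psi_0$ decays exponentially in $L^2$, so Eq. (12) gives $|\langle S,Z\rangle|\lesssim q(Z)^{1/2}$. Hence $Z_\lambda=-(K+\lambda)^{-1}S$ satisfies $q(Z_\lambda)\le C$ for all $\lambda>0$. By Eq. (12) and (L1), a subsequence converges weakly in the local form norms as $\lambda\to0$. Its limit $Z$ obeys

$$
\|Z\,1_{D\le s}\|^2\lesssim s^2\ln s,
\tag{14}
$$

and $\Psi=\Psi_0+Z$ is a rotation-invariant zero-energy solution.

*Decay of the breakup channels.* We use Agmon's weights [17]. Suppose $q\ge c$ on states supported in a bounded open set $O$, and let $\omega=e^{\delta\,{\rm dist}(\cdot,O^c)}-1$. Then (L1) gives

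$$
c\|\omega\Psi\|^2\le q(\omega\Psi)\le C\delta^2\|(1+\omega)\Psi\,1_O\|^2 .
$$

For small $\delta$, the form norm of $\omega\Psi$ is therefore at most $C\|\Psi1_O\|$. Taking $O=\{\rho/2<D<4\rho,\ d>\rho/400\}$ shows that $\Psi$ is negligible in the region $d\ge D/200$. Every remaining configuration of large diameter consists of two small, distant dimers, and has $\theta=1$ for one of the two pairings.

*The two-dimer channel.* Put $\Xi=\sqrt2\,\theta\Psi$, and let $f$ be supported in $\rho/2<|X|<4\rho$. Split $f$ with the cutoff $\chi(32r_1/|X|)\chi(32r_2/|X|)$. The inner part contributes nothing to $q_0(f,\Xi)$, by the equation for $\Psi$. On the support of the outer part, $\Xi$ is negligible. Thus $q_0(f,\Xi)$ is $O(e^{-c\rho})$ times the form norm of $f$.

The projection on $\varphi\varphi$ commutes with $q_0$, and $q_0\ge2$ on its complement. The same weighted estimate, now with $O=\{\rho/2<|X|<4\rho\}$, shows that the complementary part of $\Xi$ is negligible.

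The coefficient of $\varphi\varphi$ is a radial function of $X$ whose Laplacian is exponentially small in $H^{-1}$ on each shell. Integrating twice shows that it equals $\alpha\ln|X|+\beta$, up to a negligible term. Equation (14) forces $\alpha=1$. This proves Eq. (13) with $a_{\rm B}=e^{-\beta}$.

*Uniqueness.* The difference $\Psi'$ of two solutions of the form (13) satisfies $\|\Psi'1_{D\le s}\|\lesssim s$. Let $\omega$ fall linearly in $\ln D$ from $1$ at $D=s$ to $0$ at $D=s^2$. Then (L1) gives $q(\omega\Psi')\lesssim1/\ln s$. Letting $s\to\infty$ and using Eq. (12), we find $\Psi'=0$.

We will need a compactly supported version of $\Psi$. Let $\varphi_R$ be the normalized multiple of $\chi_{R/20}\varphi$, so that $\|k\varphi_R\|\lesssim e^{-cR}$. Put $u=\ln(|X|/a_{\rm B})$ and define

$$
\Psi_R=\chi(D/R)(\Psi-\Psi_{\rm as})+\mathcal A[\theta\,\chi_R(X)\,u\,\varphi\varphi],\qquad m_R=-2\nabla\chi_R\cdot\nabla u-u\Delta\chi_R .
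$$

This state is supported in $D\le3R$, and $\|\Psi_R\|\lesssim R\ln R$. Up to a negligible term supported in $D\ge R$, it equals $\Psi-\mathcal A[\theta(1-\chi_R)u\varphi\varphi]$. Therefore

$$
q(f,\Psi_R)=\langle f,\mathcal A[m_R\varphi_R\varphi_R]\rangle+O(e^{-cR})\,[q(f)+\|f\|^2]^{1/2}.
\tag{15}
$$

### B. Mapping hard disks to dimers

Let $L$ be large, let $n\le L$, and set

$$
R=L^{1/3},\qquad R'=L^{2/3}.
$$

We write $A\preceq B$ for $A\le C(n\ln L)^CB$.

The hard-disk Hamiltonian is $H_{\rm B}=-\frac12\sum_{i=1}^n\Delta_i$, with Dirichlet conditions at $|X_i-X_j|=a_{\rm B}$. For a symmetric $F$ in its operator domain, and for a state $\psi$ of $n+n$ fermions, we use the norms

$$
\|F\|_*=L^2\|H_{\rm B}F\|+\|F\|,\qquad \|\psi\|_*=L\,Q(\psi)^{1/2}+\|\psi\| .
$$

For a pair $p=(i,j)$, put $X_p=X_i-X_j$. Let $\mathcal C_\rho$ be the set where at least one pair has $|X_p|<\rho$, and let $\mathcal D_\rho$ be the set where at least two pairs do. Define

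$$
J_0F=\frac1{\sqrt{n!}}\int_{X\notin\mathcal C_R}dX\,F(X)\prod_iB^\dagger(X_i)|0\rangle,\qquad B^\dagger(X)=\int dr\,\varphi_R(r)\,a^\dagger(X+\tfrac r2)\,b^\dagger(X-\tfrac r2).
$$

The pairing of the atoms is unique on these configurations. Hence $J_0^\dagger J_0$ is multiplication by $1-1_{\mathcal C_R}$.

We construct a corrected map $J$ such that

$$
\|\psi-J_0J_0^\dagger\psi\|\preceq L^{-1/3}\|\psi\|_*,
\tag{16}
$$

$$
\|JF-J_0F\|+\|F-J_0^\dagger J_0F\|\preceq L^{-1/3}\|F\|_*,
\tag{17}
$$

$$
|Q(\psi,JF)-\langle\psi,J_0H_{\rm B}F\rangle|\preceq L^{-7/3}\|\psi\|_*\|F\|_* .
\tag{18}
$$

Comparing operators on different spaces through such maps follows the idea of quasi-unitary equivalence [18]. The error in Eq. (18) is smaller than the kinetic scale $L^{-2}$ by a power of $L$, and it grows only polynomially with $n$. In the derivation we normalize $\|\psi\|_*=\|F\|_*=1$.

*Step 1: Low-energy fermions form dimers.* Take a symmetric cutoff $\cos\alpha$ with $|\nabla\alpha|\lesssim1/R$. Choose it equal to $1$ when every atom has an opposite-spin partner within $R/20$ and no second neighbor within $3R$. Choose it to vanish unless the same holds with $R/10$ and $2R$. Equations (9) and (8) give

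$$
\|\psi-\psi\cos\alpha\|\preceq R/L,\qquad Q(\psi\cos\alpha)\lesssim R^{-2}.
$$

On the support of the cutoff, $Q$ is the form of $\sum_i(-\frac12\Delta_{X_i}+k_i)$. The gap of $k$ shows that the part of $\psi\cos\alpha$ orthogonal to $\varphi^{\otimes n}$ has norm $O(1/R)$. Replacing $\varphi$ by $\varphi_R$ proves Eq. (16).

*Step 2: Removing double collisions.* The Dirichlet resolvent is pointwise dominated by the free resolvent. Thus $|F|\le G$ for a function $G$ on $\mathbb R^{2n}$ with $\|(-\Delta+L^{-2})G\|\lesssim L^{-2}$.

Consider the $j=2$ coordinates of one $X_p$, or the $j=4$ coordinates of two of them. Split $G$ at momentum $1/\rho$ in these coordinates. On a ball of radius $\rho$, the high-momentum part has norm $\lesssim\rho^2L^{-2}$. By the Cauchy-Schwarz inequality, the low-momentum part has norm

$$
\lesssim\rho^{j/2}L^{-2}\Big[\int_{|k|<1/\rho}\frac{d^jk}{(k^2+L^{-2})^2}\Big]^{1/2}.
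$$

For $1\le\rho\le L$ we obtain

$$
\|F1_{\mathcal C_\rho}\|\preceq\frac\rho L,\qquad \|F1_{\mathcal D_\rho}\|\preceq\frac{\rho^2}{L^2},\qquad \|1_{\mathcal D_\rho}\nabla F\|\preceq\frac\rho{L^2}.
\tag{19}
$$

The last bound follows from the second and the integration-by-parts estimate

$$
\|\omega\nabla F\|^2\lesssim\|\omega F\|\,\|\omega\Delta F\|+\|F\nabla\omega\|^2 .
\tag{20}
$$

Equation (20) also gives $\|\nabla F\|\lesssim1/L$.

Define $F'=F\prod_{p<p'}[1-\chi_{R'}(X_p)\chi_{R'}(X_{p'})]$. By Eq. (19), the function

$$
Z_1=H_{\rm B}(F-F')
$$

has norm $\preceq L^{-2}$. It is supported in $\mathcal C_{2R'}$.

*Step 3: The form of a single collision.* Write $X=X_1-X_2$ and $Y=(X_1+X_2)/2$, and let $f=\chi_{R'/2}(X)F'$. Equation (19) gives $\|H_{\rm B}f\|\preceq1/(R'L)$.

All other pairs are at least $R'$ apart on the support of $f$. There $H_{\rm B}$ is the sum of two commuting nonnegative operators: the Dirichlet operator $-\Delta_X$ on $|X|>a_{\rm B}$, and $A=-\frac14\Delta_Y-\frac12\sum_{i\ge3}\Delta_i$. Consequently,

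$$
\|\Delta_Xf\|+\|Af\|\preceq\frac1{R'L}.
\tag{21}
$$

Fix all variables except $X$, and take integrals over $|X|>a_{\rm B}$. The radial part of $f$ is

$$
f_{\rm rad}(r)=c_0\,u(r)+\int_{a_{\rm B}}^r\ln(r/\rho)\,\Delta f_{\rm rad}(\rho)\,\rho\,d\rho ,
$$

and the integral is $O(r\|\Delta_Xf\|)$.

Bose symmetry makes $f$ even in $X$, so $f_\perp=f-f_{\rm rad}$ contains only angular momenta $|l|\ge2$. Hence

$$
{\rm Re}\langle r^{-2}f_\perp,-\Delta f_\perp\rangle=\|\nabla(f_\perp/r)\|^2-\|r^{-2}f_\perp\|^2\ge3\|r^{-2}f_\perp\|^2 .
$$

These two estimates give $\|(f-c_0u)1_{|X|\le3R}\|\lesssim R^2\|\Delta_Xf\|$.

Now define

$$
g(Y,X_3,\dots,X_n)=\frac{\langle\chi_Ru,f\rangle_X}{\langle\chi_Ru,u\rangle_X},\qquad \tilde f=f-gu .
$$

The map $f\mapsto gu$ is uniformly bounded on $L^2(a_{\rm B}<|X|<3R)$ and fixes $u$. So $\tilde f$ obeys the same estimate as $f-c_0u$. Since $\Delta_X\tilde f=\Delta_Xf$, Eq. (20) gives

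$$
\|\tilde f\,1_{|X|\le2R}\|+R\,\|1_{|X|\le2R}\nabla_X\tilde f\|\lesssim R^2\|\Delta_Xf\| .
$$

We integrate over the other variables and use Eqs. (19) and (21). The result is

$$
R\ln R\,\|g\|\preceq\frac RL,\qquad R\ln R\,\|Ag\|+\|H_{\rm B}(\chi_R\tilde f)\|\preceq\frac1{R'L}.
\tag{22}
$$

Let $g_p$ and $\tilde f_p$ be the corresponding functions for the pair $p$, and put $F_0=[1-\sum_p\chi_R(X_p)]F'$. Then $F_0$ vanishes on $\mathcal C_R$, and

$$
F'=F_0+\sum_p\chi_R(X_p)\,[g_p\,u(X_p)+\tilde f_p].
$$

Applying $H_{\rm B}$ gives

$$
H_{\rm B}F=-\tfrac12\Delta F_0+\sum_pg_p\,m_R(X_p)+Z_1+Z_2 .
\tag{23}
$$

Here $Z_2=\sum_p[\chi_Ru\,Ag_p+H_{\rm B}(\chi_R\tilde f_p)]$ is supported in $\mathcal C_{2R}$ and has norm $\preceq1/(R'L)$.

*Step 4: Inserting the four-fermion solution.* Let $\Upsilon$ be an internal four-atom state supported in $D\le3R$. We denote by $J_1[g,\Upsilon]$ the antisymmetrized product of $g$, the state $\Upsilon$ centered at $Y$, and dimers $\varphi_R$ centered at $X_3,\dots,X_n$. Its normalization is fixed by

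$$
J_1\big[g,\mathcal A(m_R\varphi_R\varphi_R)\big]=J_0\sum_pg_p\,m_R(X_p).
$$

All centers are at least $R'/2$ apart on the support of $g$. The decomposition into clusters is therefore unique, and $\|J_1[g,\Upsilon]\|=\binom n2^{1/2}\|g\|\,\|\Upsilon\|$. We define

$$
JF=J_0F_0+J_1[g,\Psi_R].
$$

Since $\|F-F_0\|\le\|F1_{\mathcal C_{2R'}}\|\preceq R'/L$, Eqs. (19) and (22) prove Eq. (17).

To compute $Q(\psi,JF)$, treat the two terms of $JF$ separately. For each, multiply $\psi$ by a symmetric cutoff that equals $1$ near the support of the term and vanishes at unit distance from it. By (L2), the matrix element is unchanged, and $Q$ becomes the sum of the cluster forms. By Eq. (8), the form norm of $\psi$ grows by at most a constant factor.

Now use $\|k\varphi_R\|\lesssim e^{-cR}$ and Eq. (15), and compare with Eq. (23). Up to an error $\preceq e^{-cR}$,

$$
Q(\psi,JF)-\langle\psi,J_0H_{\rm B}F\rangle=\langle\psi,J_1[Ag,\Psi_R]-J_0Z_2\rangle-\langle\psi,J_0Z_1\rangle .
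$$

The first term involves only configurations in which some atom has two others within $3R$. The second requires the same within $3R'$. By Eq. (9), the norms of $\psi$ on these two sets are $\preceq R/L$ and $\preceq R'/L$. The total is

$$
\preceq\frac RL\,\frac1{R'L}+\frac{R'}L\,\frac1{L^2}=2L^{-7/3},
$$

which proves Eq. (18).

### C. Energies in a finite box

We measure the box size by $\ell=L\sqrt\mu$, and consider

$$
\tfrac12\mu^{-\nu}\le\ell\le\mu^{-\nu},\qquad n\le\ell^3,\qquad w=L\ell^{-1/2}.
\tag{24}
$$

For small $\mu$ we have $\ln L\le\ell$, so the factors hidden in $\preceq$ are bounded by fixed powers of $\ell$. We fix $\nu>0$ so small that all powers $\ell^C$ below are at most $L^{1/10}$.

Let $E_{\rm F}(n,L)$ and $E_{\rm B}(n,L)$ be the ground-state energies of $n+n$ fermions and of $n$ hard disks in the square. We show that

$$
E_{\rm F}(n,L)\le\ell^5/L^2\quad\Longrightarrow\quad E_{\rm B}(n,L+4w)\le E_{\rm F}(n,L)+C/w^2,
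\tag{25}
$$

and that the same holds with F and B interchanged.

First replace the walls by the potential

$$
V(x)=\ell^6L^{-2}\min\{1,{\rm dist}(x,\text{square})/w\}.
$$

Let $\tilde K=K+\frac12\sum_{\rm atoms}V$ and $\tilde H=H_{\rm B}+\sum_{\rm disks}V$, and call the bottoms of their spectra $\tilde E_{\rm F}$ and $\tilde E_{\rm B}$. These are no larger than the corresponding box energies.

Moving the potential through $J_0$ costs at most $nR\|\nabla V\|_\infty\le\ell^CL^{-8/3}$. For $0\le E\le\ell^5/L^2$, Eqs. (17) and (18) therefore give, in the sense of forms,

$$
|\langle\psi,(\tilde K-E)JF\rangle-\langle\psi,J_0(\tilde H-E)F\rangle|\le\ell^CL^{-7/3}\|\psi\|_*\|F\|_* .
\tag{26}
$$

*Upper bound.* Suppose $\tilde E_{\rm B}\le\ell^5/L^2$. Choose a normalized $F$ with $\|(\tilde H-\tilde E_{\rm B})F\|\le L^{-3}$, and put $\psi=JF$. Then $\|F\|_*\le\ell^C$ and $\|\psi\|=1+o(1)$. Equation (26) first gives

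$$
L^2Q(\psi)\le\ell^C(1+L^{-1/3}\|\psi\|_*),
$$

so that $\|\psi\|_*\le\ell^C$. A second use of Eq. (26) gives $\tilde E_{\rm F}\le\tilde E_{\rm B}+L^{-2}$.

*Lower bound.* Suppose $\tilde E_{\rm F}\le\ell^5/L^2$, but $\tilde E_{\rm B}>\tilde E_{\rm F}+L^{-2}$. Choose a normalized $\psi$ with $\|(\tilde K-\tilde E_{\rm F})\psi\|\le L^{-3}$, and set

$$
F=(\tilde H-\tilde E_{\rm F})^{-1}J_0^\dagger\psi .
$$

Then $\|\psi\|_*\le\ell^C$ and $\|F\|_*\le\ell^CL^2$. Equation (26) gives $\|J_0^\dagger\psi\|^2\le\ell^CL^{-1/3}$, which contradicts Eq. (16). Hence $\tilde E_{\rm B}\le\tilde E_{\rm F}+L^{-2}$.

Finally we restore the walls. In a state of energy at most $2\ell^5/L^2$, the probability that any particle lies farther than $w$ from the square is $O(1/\ell)$. Multiply an approximate ground state by a function of the largest such distance, falling from $1$ at $w$ to $0$ at $2w$. By (L1), or its usual bosonic version, the energy rises by at most $C/w^2$. This proves Eq. (25) in both directions.

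## IV. Thermodynamic limit

### A. Cutting a box without breaking dimers

It remains to reduce an arbitrarily large square to squares of the size (24). The usual localization assigns each particle to a small box independently, which here would break dimers. We instead halve the square repeatedly and keep close pairs together.

Let $\psi$ be an optimal state in Eq. (4), with $\ell=L\sqrt\mu\ge\mu^{-\nu}$. Put

$$
W=L\ell^{-1/10},\qquad L'=L/2+W .
$$

We use two lengths $s\le v\ll W$, to be chosen below.

Call an atom *regular* if it has no neighbor within $6s$, or if it has exactly one and that neighbor is within $s$. The expected number $I$ of irregular atoms satisfies

$$
I\le T_{6s}+U_s,\qquad I\le M_{6s}.
\tag{27}
$$

Cut $[0,L]^2$ along the lines $x=\zeta$ and $y=\zeta$, and let $\Sigma_r$ be the $r$-neighborhood of these lines. Averaging over $\zeta\in[L/2,L/2+W/2]$ gives a cut for which $\Sigma_{20v}$ contains, in expectation, $\lesssim(v/W)N$ atoms and $\lesssim(v/W)I$ irregular atoms.

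There is a symmetric function $\Theta$ with values in $[0,1]$ and $|\nabla\Theta|\lesssim1/s$ which has two properties.

- It equals $1$ if all atoms in $\Sigma_{20v}$ are regular.
- Where it is positive, each atom in $\Sigma_{10v}$ has at most one neighbor within $5s$, and that neighbor is within $2s$.

To construct it, take for each atom a cutoff in its position and its two nearest-neighbor distances, and then take the minimum over the atoms. The minimum keeps the Lipschitz constant independent of $N$. We have

$$
1-\|\Theta\psi\|^2\lesssim\frac vWI,\qquad \|\psi\nabla\Theta\|^2\lesssim\frac vW\frac I{s^2}.
$$

Choose one-body functions $\omega_1,\dots,\omega_4$ with $\sum_j\omega_j^2=1$ and $|\nabla\omega_j|\lesssim1/v$. Outside $\Sigma_v$, let them equal the indicators of the four quadrants.

Where $\Theta>0$, join two atoms into a group if both lie in $\Sigma_{10v}$ and their distance is at most $2s$. Every other atom forms a group by itself. For an assignment $\sigma$ of atoms to quadrants, define

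$$
\omega_\sigma=\prod_{\rm groups}\omega_{\sigma({\rm group})}(\text{center of the group}).
$$

If $\sigma$ splits a group, set $\omega_\sigma=0$. Then $\sum_\sigma\omega_\sigma^2=1$.

The grouping changes only at the boundary of $\Sigma_{10v}$, near which every $\omega_j$ equals $0$ or $1$. Thus $\Theta\omega_\sigma$ is Lipschitz. Moreover, $\sum_\sigma|\nabla\omega_\sigma|^2$ is at most $C/v^2$ times the number of atoms in $\Sigma_{10v}$.

Atoms assigned to different quadrants are at least $5s$ apart. Indeed, if they were closer, the segment between their group centers would meet $\Sigma_v$. Both atoms would then lie in $\Sigma_{10v}$, and would belong to the same group.

By (L2), $\Theta\omega_\sigma\psi$ therefore describes four noninteracting Fermi systems, each within a square of side $L'$. The variational equation for $\psi$ gives $Q(\psi,\Theta^2\psi)=Q(\psi)\|\Theta\psi\|^2$. Summing (L1) over $\sigma$, we obtain

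$$
L^2p(L)\le4L'^2p(L')+C\,\frac vW\Big(\frac N{v^2}+\frac I{s^2}\Big),
\tag{28}
$$

provided $(v/W)I$ is small.

We choose the lengths in two ranges. In both we use $Q\le\mu N/2$, Eq. (11), and $|\ln\mu|\lesssim\ln\ell$.

(i) For $\ell\le\mu^{-3/4}$, take $v=\mu^{-1/2}$ and $s=\ln^2\mu$. Equations (9) and (27) give $I\lesssim\mu Ns^2\ln s$. Since $v/W=\ell^{-9/10}$, we have $(v/W)I\lesssim\mu\,\ell^{11/10}|\ln\mu|^6\ll1$. The error in Eq. (28) is $\lesssim\mu N\ell^{-9/10}\ln s$.

(ii) For $\ell>\mu^{-3/4}$, take $v=1$ and $s=1/L$. Equations (10) and (27) give $I\lesssim NL^{-2}\ln^2L$, so again $(v/W)I\ll1$. Since $\mu W\ge\ell^{7/30}$, the error is $\lesssim\mu N\ell^{-7/30}\ln^2\ell$.

In both ranges the error is $\lesssim\mu^2L^2\ell^{-1/5}$. Using Eq. (11) once more, we get

$$
p(L)\le p(L')+C\mu^2|\ln\mu|\,\ell^{-1/10}.
$$

We iterate until $\ell$ enters the range (24). Since $L/2\le L'\le2L/3$, the errors are bounded by a geometric series. Hence

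$$
P_{\rm F}\le\sup_{\mu^{-\nu}/2\le\ell\le\mu^{-\nu}}p(L)+C\mu^{2+\nu/10}|\ln\mu| .
\tag{29}
$$

### B. Equation of state

We first state the bosonic input. Theorem 1.1 of Ref. [12] covers hard disks. In our units it gives the energy density at low density $n_{\rm B}$ as

$$
e_{\rm B}(n_{\rm B})=\frac{2\pi n_{\rm B}^2}{y+\ln y-2\gamma-\frac12-\ln\pi+o(1)},\qquad y=\ln\frac1{n_{\rm B}a_{\rm B}^2}.
\tag{30}
$$

The pressure is $P_{\rm B}=\sup[\mu n_{\rm B}-e_{\rm B}]$. At the maximum, $n_{\rm B}/y=[1+o(1)]\mu/4\pi$. Inserting this into the denominator of Eq. (30) gives

$$
P_{\rm B}(\mu)=\frac{\mu^2}{8\pi}\Big[\ln\frac4{\mu a_{\rm B}^2}-2\gamma-\frac12+o(1)\Big].
\tag{31}
$$

Placing boxes a distance $a_{\rm B}$ apart shows that, for every $n$ and $L$,

$$
\mu n-E_{\rm B}(n,L)\le(L+a_{\rm B})^2P_{\rm B}(\mu).
\tag{32}
$$

*Upper bound on $P_{\rm F}$.* Take $L$ and $w$ as in Eq. (24), and an optimal fermionic state. By Eq. (11), it has $N\le\ell^3$ and $Q\le\ell^5/L^2$. Equation (9) then gives $T_{3R}+U_{R/20}<1$. Some configurations therefore consist entirely of separated dimers, so $N_\uparrow=N_\downarrow$. Equations (25) and (32) yield

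$$
L^2p(L)\le(L+4w+a_{\rm B})^2P_{\rm B}+C/w^2 .
$$

Thus $p(L)\le P_{\rm B}+C\mu^2|\ln\mu|\,\ell^{-1/2}$. Combining this with Eq. (29),

$$
P_{\rm F}\le P_{\rm B}+C\mu^{2+\nu/10}|\ln\mu| .
\tag{33}
$$

*Lower bound on $P_{\rm F}$.* For hard disks the usual localization applies. Use a one-body partition of unity of period $L-2w$, with supports of side $L$, and drop the repulsion between particles assigned to different boxes. The cost is $C/w^2$ per particle. With $\mu'=\mu+C/w^2=\mu(1+C/\ell)$, this gives

$$
(L-2w)^2P_{\rm B}(\mu)\le\max_n\,[\mu'n-E_{\rm B}(n,L)].
$$

The maximizing $n$ has $E_{\rm B}\le\mu'n$. Equations (32) and (31) at chemical potential $2\mu'$ then give $n\lesssim\ell^2|\ln\mu|$. Hence Eq. (25) applies with F and B interchanged, and

$$
(L-2w)^2P_{\rm B}\le(L+4w)^2P_{\rm F}+C(n+1)/w^2 .
$$

It follows that

$$
P_{\rm B}\le P_{\rm F}+C\mu^{2+\nu/2}|\ln\mu| .
\tag{34}
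$$

Equations (33) and (34) prove Eq. (1) with $\vartheta=\nu/11$. Equation (2) follows from Eq. (31).

The canonical equation of state is the Legendre transform $e(n_{\rm B})=\sup_\mu[\mu n_{\rm B}-P(\mu)]$. For both gases, $P(\mu)/\mu$ is nondecreasing, and at low density it exceeds $n_{\rm B}$ at $\mu=n_{\rm B}$. Only $0\le\mu\le n_{\rm B}$ therefore contributes, and the two energy densities differ by $O(n_{\rm B}^{2+\vartheta})$.

Restoring units, the energy density $E$ of the Fermi gas at atom density $2n_{\rm B}$ is

$$
E=-n_{\rm B}\varepsilon_{\rm B}+e_{\rm B}(n_{\rm B})+O\Big(\frac{n_{\rm B}^2}{m}\,(n_{\rm B}a_{\rm 2D}^2)^{\vartheta}\Big),\qquad \varepsilon_{\rm B}=\frac4{ma_{\rm 2D}^2e^{2\gamma}}.
\tag{35}
$$

In the variables of Ref. [6], put $\eta=\ln(k_{\rm F}a_{\rm 2D})$ and $\kappa=a_{\rm B}/a_{\rm 2D}$, and let $E_{\rm FG}$ be the energy density of the free Fermi gas. As $\eta\to-\infty$,

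$$
\frac{E+n_{\rm B}\varepsilon_{\rm B}}{E_{\rm FG}}=\frac12\,\frac1{y+\ln y-2\gamma-\frac12-\ln\pi+o(1)},\qquad y=\ln\frac{4\pi}{\kappa^2}-2\eta .
\tag{36}
$$

The asymptote $1/(2y)$ used in Ref. [6] is the leading term of this exact expansion.

## V. Summary

We have proved that the dilute 2D Fermi gas with zero-range attraction has the equation of state of bosonic hard disks, up to a relative correction bounded by a power of the density. The disk diameter is the exact four-body scattering length. This establishes the Popov form found in the GPF theory, with all non-Gaussian fluctuations included, and identifies its constant term.

The result also answers the question of an exact low-density expansion raised in Ref. [6], at every logarithmic order. Any further logarithmic term of the hard-disk expansion, such as the one calculated by Mora and Castin [8], holds for the Fermi gas if and only if it holds for hard disks.

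We have not evaluated $a_{\rm B}$, for which the numerical value remains $a_{\rm B}\simeq0.56a_{\rm 2D}$ [9]. We have also not optimized $\vartheta$ or estimated $C$, so Eq. (1) gives no error bar at a given experimental density. The leading power correction, where the dimer effective range and three-dimer scattering should enter, remains to be determined.

## Appendix A: Locality of the zero-range form

Griesemer and Hofacker [14] proved that, for a fixed number of distinguishable particles in the plane, the Hamiltonian of Ref. [13] is a norm-resolvent limit of Schrödinger operators with suitably rescaled pair potentials. We take bounded potentials of range $\varepsilon\to0$ between unlike atoms and call the forms $Q_\varepsilon$.

The spectra are half-lines, because the center of mass moves freely. Norm-resolvent convergence therefore gives a common lower bound for small $\varepsilon$. It follows that the forms converge in the sense of Mosco [19]. In particular, $\liminf Q_\varepsilon(\psi_\varepsilon)\ge Q(\psi)$ whenever $\psi_\varepsilon\to\psi$, and each $\psi$ has a recovery sequence along which $Q_\varepsilon(\psi_\varepsilon)\to Q(\psi)$.

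For local potentials we have the standard identity

$$
Q_\varepsilon(\chi\psi_\varepsilon)={\rm Re}\,Q_\varepsilon(\psi_\varepsilon,\chi^2\psi_\varepsilon)+\|\psi_\varepsilon\nabla\chi\|^2 .
\tag{A1}
$$

Let $\psi_\varepsilon$ be a recovery sequence. Scale $\chi$ so that $|\chi|\le1/2$, and add the identities for $\chi$ and $\sqrt{1-\chi^2}$. This shows that $\chi\psi_\varepsilon$ has bounded energy. The same holds for $\chi^2\psi_\varepsilon$.

If $\phi_\varepsilon\to\phi$ with bounded energy, then $Q_\varepsilon(\psi_\varepsilon,\phi_\varepsilon)\to Q(\psi,\phi)$. This follows by applying the lower-limit inequality to $\psi_\varepsilon+t\phi_\varepsilon$ and letting the complex number $t$ tend to zero. Passing to the limit in Eq. (A1) proves (L1).

If $\chi=1$ near the support of $\psi$, Eq. (A1) shows that $\chi\psi_\varepsilon$ is again a recovery sequence. Recovery sequences can thus be supported arbitrarily close to the support of their limit. This proves the first statement of (L2).

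If the groups stay a positive distance apart, the potentials between them vanish on such a sequence for small $\varepsilon$. The sum of the group forms is then at most $Q(\psi)$. Exchanging the roles of the coupled and uncoupled Hamiltonians gives equality.

## Appendix B: Counting unpaired and crowded atoms

We derive Eqs. (9) and (10) for a normalized state, writing $Q=Q(\psi)$.

Equations (5) and (6) give $\|f\|^2\|\xi(x)\|^2\lesssim\epsilon^2+\|a(hf)\psi\|^2$. Integrating over $x$ and $1\le t\le2$, we find

$$
\|\xi\|^2\lesssim Q+N .
\tag{B1}
$$

*1. The contact amplitude varies slowly.* By Eq. (7), there are times $t_1\in[1,2]$ and $t_2\in[3,4]$ with $\int dx\,\epsilon(t_j,x)^2\le2Q$. Put $\epsilon(x)=\epsilon(t_1,x)+\epsilon(t_2,x)$.

Fix $|x-y|\le1$. We write $\approx$ for equality up to a vector of norm $\lesssim\epsilon(x)+\epsilon(y)$. This relation is preserved by the bounded operators used below.

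Let $f=f_{t_1,x}$ and $g=f_{t_j,y}$. Equation (6) gives

$$
2a(f)a(hf)\psi\approx-b^\dagger(f)a(f)\xi(x)\approx0 .
$$

Applying $a(f)a(hf)$ to $r_\downarrow(t_j,y)$ therefore gives $a(f)a(hf)a^\dagger(g)\xi(y)\approx0$. We reorder the operators:

$$
a(f)a(hf)a^\dagger(g)=a(G_j)+a^\dagger(g)a(f)a(hf),\qquad G_j=\langle hf,g\rangle f-\langle f,g\rangle hf .
$$

Multiplication by $a^\dagger(g)$ removes the last term, so $a^\dagger(g)a(G_j)\xi(y)\approx0$. We also have $a(g)a(G_j)\xi(y)=-a(G_j)a(g)\xi(y)\approx0$. By Eq. (5), $a(G_j)\xi(y)\approx0$.

Explicitly, with $\tau_j=t_1+t_j$,

$$
G_j=p_{\tau_j}(x-y)\,[\lambda(\tau_j)f-hf],\qquad \lambda(\tau)=1+\frac1\tau-\frac{|x-y|^2}{4\tau^2}.
$$

On $[2,6]$ we have $\lambda'\le-1/48$, and $\tau_2-\tau_1\ge1$. The two relations can thus be solved with bounded coefficients, giving

$$
a(f)\xi(y)\approx0,\qquad a(hf)\xi(y)\approx0 .
\tag{B2}
$$

The same holds for $b$, by spin symmetry.

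Now take $g=f_{t_1,y}$. Equations (6) and (B2) give

$$
0=2\{a(hf),b(hg)\}\psi\approx-a(hf)a^\dagger(g)\xi(y)+b(hg)b^\dagger(f)\xi(x)\approx\langle hf,g\rangle\,[\xi(x)-\xi(y)].
$$

The scalar $\langle hf,g\rangle$ is bounded below by a positive constant. Integrating, and dividing a general displacement into steps of length at most one, we obtain

$$
\|\xi(\cdot+z)-\xi\|\lesssim(1+|z|)\sqrt Q .
\tag{B3}
$$

*2. Each atom comes with a partner.* Apply $e^{-th}$ to the $x$ dependence of $r_\uparrow(t,x)$ and integrate over $t$. Since $\int_0^\infty2he^{-2th}dt=1$,

$$
a(x)\psi=e(x)+\int_0^\infty dt\int dz\;p_t(z)\,b^\dagger(f_{t,x+z})\,\xi(x+z).
\tag{B4}
$$

Here $e=\int dt\,e^{-th}r_\uparrow$, and Eq. (7) gives $\|e\|\lesssim\sqrt Q$. A similar formula holds for $b(x)\psi$. The measure $p_t(z)\|f_{t,0}\|\,dt\,dz$ is finite and has an exponential moment in $|z|$.

Project Eq. (B4) on configurations with no down atom within $s$ of $x$. Only the part of $f_{t,x+z}$ outside that disk contributes, and

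$$
\int dt\,dz\;p_t(z)\,\|f_{t,z}1_{|\cdot|>s}\|\lesssim e^{-cs}.
$$

Thus $\sqrt{U_s}\lesssim\sqrt Q+e^{-cs}\|\xi\|$. With Eq. (B1), this proves the second bound in Eq. (9).

*3. A contact excludes other atoms.* Let $g=f_{t_1,y}$ and $\mathcal B_y=2b(g)a(hg)/\|g\|^2$. By Eq. (6), $\|\mathcal B_y\psi-\xi(y)\|\lesssim\epsilon(y)$.

Let $c^\dagger$ stand for $a^\dagger$ or $b^\dagger$. One of the two factors in $\mathcal B_y$ anticommutes with it. For any one-body function $f'$ and any point $y'$, this gives

$$
\|\mathcal B_yc^\dagger(f')\xi(y')\|\lesssim\|f'\|\big(\|b(g)\xi(y')\|+\|a(hg)\xi(y')\|\big)\lesssim\|f'\|\big(\epsilon(y)+\|\xi(y')-\xi(y)\|\big).
$$

The last step uses Eq. (B2) with $x=y$.

Apply $\mathcal B_y$, which commutes with $a(x)$ and $b(x)$, to Eq. (B4). Equation (B3) then yields

$$
\iint_{|x-y|\le1}dx\,dy\,\big(\|a(x)\mathcal B_y\psi\|^2+\|b(x)\mathcal B_y\psi\|^2\big)\lesssim Q .
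$$

Let $d(y)$ denote the distance from $y$ to the nearest of the remaining $N-2$ atoms. The number of atoms in the unit disk around $y$ is at least $1_{d(y)\le1}$. Therefore

$$
\int dy\,\|1_{d(y)\le1}\,\xi(y)\|^2\lesssim Q .
\tag{B5}
$$

*4. Extending the exclusion to distance $s$.* Let $\bar\xi$ be the convolution of $\xi$ with a fixed smooth, compactly supported probability density. By Eq. (B3), $\|\bar\xi-\xi\|+\|\nabla\bar\xi\|\lesssim\sqrt Q$. Hence Eq. (B5) also holds for $\bar\xi$.

Following Dyson's nearest-neighbor argument [20], fix the other atoms and divide the $y$ plane into their Voronoi cells. Each cell is star-shaped around its atom. On a ray of length $\rho\le s$, any function $j$ satisfies

$$
\int_0^\rho|j|^2r\,dr\lesssim s^2\ln s\,\Big[\int_0^\rho|j'|^2r\,dr+\int_0^{\min(\rho,1)}|j|^2r\,dr\Big].
$$

For $\rho\le1$ this is trivial. For $\rho>1$ it follows by comparing $j(r)$ with its values on $[\frac12,1]$ and using the Cauchy-Schwarz inequality. Applying it to $\bar\xi$ gives

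$$
\int dy\,\|1_{d(y)\le s}\,\xi(y)\|^2\lesssim s^2\ln s\;Q .
\tag{B6}
$$

Now project Eq. (B4) on configurations with at least two atoms within $s$ of $x$. The operator $b^\dagger$ supplies at most one of them. We may therefore restrict $\xi(x+z)$ to $d(x+z)\le s+|z|$. Equation (B6) gives $\sqrt{T_s}\lesssim s\sqrt{\ln s}\,\sqrt Q$, which is the first bound in Eq. (9).

*5. Very close atoms.* Put $\tau=s^2\le1/4$, and define

$$
\mathcal I(t)=\int dx\,\big(\|a(hf_{t,x})\psi\|^2+\|b(hf_{t,x})\psi\|^2\big)=\Big\langle\sum_ih_i^2e^{-2th_i}\Big\rangle .
$$

By Eq. (6), $\mathcal I(t)\lesssim\int dx\,\epsilon(t,x)^2+\|f_{t,0}\|^2\|\xi\|^2$. With Eq. (B1), this gives $\int_\tau^\infty\mathcal I\,dt\lesssim|\ln\tau|(Q+N)$ and

$$
\mathcal N_\tau:=\Big\langle\sum_i(1-e^{-2\tau h_i})\Big\rangle=4\int_0^\infty\min(t,\tau)\,\mathcal I(t)\,dt\lesssim\tau|\ln\tau|\,(Q+N).
\tag{B7}
$$

Next write $b(f_\tau)a(f_\tau)=\int_\tau^\infty dt\,[b(f_t)a(hf_t)+b(hf_t)a(f_t)]$. Equation (5) and the Cauchy-Schwarz inequality give

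$$
\int dx\,\|b(f_{\tau,x})a(f_{\tau,x})\psi\|^2\lesssim\ln^2\!\tau\;(Q+N).
\tag{B8}
$$

Consider the square of side $2s$ centered at $x$, and let $g_x$ be its normalized constant mode. Let $n_\uparrow,n_\downarrow$ be the occupations of this mode, let $N_x$ be the number of atoms in the square, and put $N_x^\perp=N_x-n_\uparrow-n_\downarrow$. These operators commute, and the Pauli principle gives

$$
N_x1_{N_x\ge2}\le2n_\uparrow n_\downarrow+3N_x^\perp .
$$

Two atoms within distance $s$ lie in the same square for a set of centers of area at least $s^2$. Hence

$$
M_s\le s^{-2}\int dx\,\langle2n_\uparrow n_\downarrow+3N_x^\perp\rangle .
$$

The Fourier transform of $g_0$ is $2s\,{\rm sinc}(sk_1)\,{\rm sinc}(sk_2)$. The contribution of $N_x^\perp$ is therefore $\lesssim\mathcal N_\tau$.

For the other term, write $g_x=2sf_{\tau,x}+g_x'$. Both pieces have bounded norm, and $|\hat g'(k)|^2\lesssim s^2\min(1,\tau h_k)$. Consequently,

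$$
s^{-2}\int dx\,\langle n_\uparrow n_\downarrow\rangle\lesssim s^2\int dx\,\|b(f_{\tau,x})a(f_{\tau,x})\psi\|^2+\mathcal N_\tau .
$$

Equations (B7) and (B8) now prove Eq. (10).
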